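\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{hypB}{Hypothesis B}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Sharp moment bounds under a Backlund condition]{Sharp moment bounds for products of $L$-functions under a uniform Backlund condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
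Mixed moments of distinct cuspidal automorphic $L$-functions are known to have order $T(\log T)^{k_1^2+\dots+k_r^2}$ under the Generalized Riemann Hypothesis and the Generalized Ramanujan Conjecture. We remove the second assumption, and replace the first by a uniform version of Backlund's criterion for the Lindel\"of Hypothesis. Zeros may lie anywhere in the critical strip, as long as those off the critical line do not crowd together. The upper bound is new even for the Riemann zeta function. It comes from an unconditional inequality between moments and crowded zeros, which has a converse up to a power of $\log T$. Under the same condition we find the order of joint large deviations, and of shifted moments in short intervals.
\end{abstract}

\maketitle

\section{Introduction}
Much of what is known about the size of $L$-functions on the critical line comes from their moments. For the Riemann zeta function one expects
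\begin{equation}\label{zeta}
\int_1^T|\zeta(\tfrac12+it)|^{2k}\dd t\asymp T(\log T)^{k^2}
\end{equation}
for every $k>0$. The lower bound is a theorem \cite{RS1,HS}, and so is the upper bound when $k\le2$ \cite{HRS}. For larger $k$ the upper bound was proved by Harper \cite{Har} under the Riemann Hypothesis, following Soundararajan \cite{Sou}.

More generally, let $\pi_1,\dots,\pi_r$ be distinct unitary cuspidal automorphic representations of $\mathrm{GL}(m_1),\dots,\mathrm{GL}(m_r)$ over $\mathbb Q$, let $k=(k_1,\dots,k_r)$, and put
\[
I_k(T)=\int_1^T\prod_{j=1}^r|L(\tfrac12+it,\pi_j)|^{2k_j}\dd t .
\]
Sharpening a bound of Milinovich and Turnage-Butterbaugh \cite{MT}, Hagen \cite{Hag1} showed that $I_k(T)\asymp T(\log T)^{k_1^2+\dots+k_r^2}$ for all $k_j>0$ under the Generalized Riemann Hypothesis (GRH) and the Generalized Ramanujan Conjecture (GRC). Parts of this are now unconditional. For Dirichlet characters and holomorphic cusp forms, Hagen \cite{Hag2} obtained the lower bound for all $k$ and the upper bound for $\sum m_jk_j\le2$. Gun, Kumar and Thakur \cite{GKT} obtained lower bounds in any degree when the ratios $k_i/k_j$ are rational, using Hypothesis H, which has been proved by Jiang \cite{Jia}. In the full range of $k$, the only proofs of the upper bound that we know of rest on GRH.

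An unconditional proof is not in sight, because the upper bound for all $k$ implies the Lindel\"of Hypothesis. We ask how much more than Lindel\"of is needed. By a theorem of Backlund, the Lindel\"of Hypothesis holds if and only if, for each $\sigma_0>\frac12$, there are $o(\log T)$ zeros $\beta+i\gamma$ with $\beta\ge\sigma_0$ and $T\le\gamma\le T+1$. See \cite[Theorem 13.5]{Tit}, and \cite{CG} for general $L$-functions. We shall show that it is enough for this criterion to hold uniformly as one approaches the critical line.

Let $\rho=\beta+i\gamma$ be a zero of an $L$-function $L(s)$ with $\beta>\frac12$ and $\gamma\ge2$. Counting zeros with multiplicity, set
\[
d(\rho)=(\beta-\tfrac12)\log\gamma,\qquad
n(\rho)=\#\{\rho':L(\rho')=0,\ |\rho'-\rho|\le\tfrac12(\beta-\tfrac12)\}.
\]
Up to a constant factor, $d(\rho)$ is the average number of zeros, on or off the line, in a range of ordinates as long as this disc is wide. We call $\rho$ \emph{$\eta$-crowded} if $n(\rho)\ge\eta\,d(\rho)$.

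\begin{hypB}
We have $n(\rho)=o(d(\rho))$ as $d(\rho)\to\infty$. That is, for each $\eta>0$ there is a $d_0$ such that no zero with $d(\rho)\ge d_0$ is $\eta$-crowded.
\end{hypB}

If this is required only in each fixed half-plane $\beta\ge\sigma_0>\frac12$, it is exactly Backlund's criterion. Under GRH it is vacuous. It also holds if every unit range of ordinates contains a bounded number of zeros off the line, wherever in the strip they lie. It places no restriction on the number of zeros within $O(1/\log\gamma)$ of the line.

\begin{thm}\label{main}
Let $\pi_1,\dots,\pi_r$ be as above, and assume Hypothesis B for each $L(s,\pi_j)$. Then for all real $k_1,\dots,k_r>0$,
\[
I_k(T)\asymp T(\log T)^{k_1^2+\dots+k_r^2}.
\]
\end{thm}

No form of GRC is assumed. The substance of the theorem is the upper bound, which is a special case of the first part of the next result. Write
\[
\Sigma_\pi(T;\eta,A,d_0)=\sum_{\rho}e^{Ad(\rho)},
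\]
where the sum is over the $\eta$-crowded zeros of $L(s,\pi)$ with $\gamma\le T$ and $d(\rho)\ge d_0$.

\begin{thm}\label{uncond}
The following statements hold unconditionally.
\begin{enumerate}
\item[(i)] Given $\pi_1,\dots,\pi_r$ and $k_1,\dots,k_r>0$, there are $\eta,A>0$ such that, for every fixed $d_0$,
\[
I_k(T)\ll T(\log T)^{k_1^2+\dots+k_r^2}+(\log T)^A\sum_{j=1}^r\Sigma_{\pi_j}(2T;\eta,A,d_0).
\]
\item[(ii)] Given $\pi$ and $\eta,A>0$, there are $q,C>0$ such that
\[
\Sigma_\pi(T;\eta,A,0)\ll(\log T)^C\Big(T+\int_1^{2T}|L(\tfrac12+it,\pi)|^{2q}\dd t\Big).
\]
\end{enumerate}
\end{thm}

Thus all moments of $L(s,\pi)$ obey the sharp upper bound if, for all $\eta$ and $A$, we have $\Sigma_\pi\ll T(\log T)^{-A}$ with some $d_0$. Conversely, they can do so only if $\Sigma_\pi\ll T(\log T)^{O(1)}$ for all $\eta$ and $A$. The sufficient condition and the necessary one differ by a power of $\log T$.

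\subsection{Independence of $L$-functions in the large deviations range}
Selberg's central limit theorem has a joint version, due to Bombieri and Hejhal \cite{BH} under a zero density hypothesis. It says that the $\log|L(\frac12+it,\pi_j)|$ behave like independent Gaussians of variance $\frac12\log\log T$. At $v_j\asymp\sqrt{\log\log T}$ standard deviations, Hagen \cite{Hag1} showed under GRH and GRC that the joint tail is $\exp(-(1+o(1))\sum v_j^2/2)$, improving on Inoue and Li \cite{IL}. For $\zeta$ alone the exact order of the tail is known. The lower bound, and the upper bound in a restricted range, are due to Arguin and Bailey \cite{AB1,AB2}. The upper bound in general is due to Arguin, Bailey and Roberts \cite{ABR}, under the Riemann Hypothesis. We obtain the exact order for any number of $L$-functions.

\begin{thm}\label{tails}
Under the assumptions of Theorem \ref{main}, for every fixed $C>0$ and uniformly for $0\le v_j\le C\sqrt{\log\log T}$,
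\[
\frac1T\meas\Big\{t\in[T,2T]:\frac{\log|L(\frac12+it,\pi_j)|}{\sqrt{\frac12\log\log T}}\ge v_j,\ 1\le j\le r\Big\}\asymp\prod_{j=1}^r\frac{e^{-v_j^2/2}}{1+v_j}.
\]
\end{thm}

\subsection{Other moments}
The proof of Theorem \ref{main} allows shifts and short intervals, and does not need the $L$-functions to be primitive.

\begin{thm}\label{shifted}
Let each of $L_1,\dots,L_r$ be a unitary cuspidal automorphic $L$-function over $\mathbb Q$ or a Dedekind zeta function, with repetitions allowed. Let $a_j(p)$ be the $p$th Dirichlet coefficient of $L_j$. Assume Hypothesis B for each $L_j$, and fix $0<\theta\le1$. Then
\[
\frac1H\int_T^{T+H}\prod_{j=1}^r|L_j(\tfrac12+i(t+t_j))|^{2k_j}\dd t\asymp\exp\Big(\sum_{p\le T}\frac1p\Big|\sum_{j=1}^rk_ja_j(p)p^{-it_j}\Big|^2\Big)
\]
for large $T$, uniformly for $T^\theta\le H\le T$, real $|t_j|\le T/2$ and bounded $k_j\ge0$.
\end{thm}

For $H=T$, the upper bound was proved for $\zeta$ by Curran \cite{Cur} under the Riemann Hypothesis. Both bounds were proved for Dedekind zeta functions by Durkan, Karak and Mahatab \cite{DKM1,DKM2}, under GRH for the Galois closure.

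\begin{cor}
Let $E$ be a number field such that $\zeta_E$ satisfies Hypothesis B. Let $G$ be the Galois group of the normal closure of $E$, and $G_0$ the subgroup fixing $E$. Then for every $k>0$,
\[
\int_1^T|\zeta_E(\tfrac12+it)|^{2k}\dd t\asymp T(\log T)^{k^2\,\#(G_0\backslash G/G_0)}.
\]
\end{cor}

\begin{proof}
At an unramified prime, the coefficient of $\zeta_E$ is the number of fixed points of Frobenius on $G/G_0$. The mean square of this number over $G$ is $\#(G_0\backslash G/G_0)$. Now combine the Chebotarev density theorem with Theorem \ref{shifted}, and sum over dyadic intervals.
\end{proof}

\subsection{Proof strategy}
The arguments in \cite{Sou,Har,Hag1} start from Soundararajan's bound for $\log|L|$ by a sum over primes. That bound comes from the explicit formula, and it is where GRH enters. We replace it by an induction on the distance $V/\log T$ from the critical line, which is halved at each step.

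Near a given height $t$ we carry two statements. The first says that, to the right of $\frac12+V/\log T$, the $L$-function is close to its Euler product truncated at a small power of $T$. The second says that, all the way to the critical line, $\log|L|$ exceeds the sum over primes up to $T^{1/V}$ by at most $\varepsilon V$. If there are no crowded zeros, a rescaled form of Backlund's argument takes us from the first statement to the second. The two constants theorem then gives the first statement with $V/2$ in place of $V$.

A step can also fail because some Dirichlet polynomial is large. This has probability at most $e^{-cV}$, even after weighting by a short Euler product, and $c$ does not depend on $\varepsilon$. Stopping at the first failure costs only $e^{O(\varepsilon V)}$. So for small $\varepsilon$ the sum over $V$ converges.

Several ingredients are borrowed. Dividing by a finite Euler product in order to detect zeros goes back to Bohr and Landau, and a zero-free abscissa depending on $t$ to Selberg. Tur\'an \cite{Tur} derived the density hypothesis from a conjecture on the number of zeros in small squares. Aryan \cite{Ary} replaced the Riemann Hypothesis by a non-clustering assumption in a problem on simple zeros. Our mean values use the blocks of primes and truncated exponentials of Harper \cite{Har} and Radziwi\l\l--Soundararajan \cite{RS2}. The use of band-limited test functions for large deviations follows the spirit of \cite{AB1,ABR}. Inoue \cite{Ino} has run Harper's method without the Riemann Hypothesis by means of zero density estimates, with a loss in the exponent.

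We have not been able to deduce \eqref{zeta} from the Lindel\"of Hypothesis alone, nor to close the logarithmic gap in Theorem \ref{uncond}.

Section 2 collects the facts we need about $L$-functions and Dirichlet polynomials. Section 3 carries out the induction. Sections 4 and 5 prove the lower and upper bounds for moments, together with Theorem \ref{uncond}. Section 6 proves Theorem \ref{tails}.

\section{Background on $L$-functions and some estimates}

\subsection{The $L$-functions and their coefficients}
Each $L$-function under consideration has the form
\[
L(s)=\prod_p\prod_{i=1}^m\big(1-\alpha_i(p)p^{-s}\big)^{-1}=\exp\Big(\sum_n\frac{b(n)}{n^s}\Big)\qquad(\re s>1).
\]
Here $b$ is supported on prime powers, $b(p^\ell)=a(p^\ell)/\ell$ and $a(p^\ell)=\sum_i\alpha_i(p)^\ell$. We use two sets of properties.
\begin{enumerate}
\item[(L1)] For some $\varpi>0$ we have $|\alpha_i(p)|\le p^{1/2-\varpi}$. Moreover $\sum_{n\le y}|a(n)|^2\Lambda(n)/n\ll\log y$.
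\item[(L2)] $L$ is meromorphic, with at most one pole, which lies on $\re s=1$. It grows polynomially in vertical strips. For suitable $Q>0$ and $\mu_i\in\mathbb C$, the function $\Phi(s)=Q^s\prod_{i\le m}\Gamma(\frac{s+\mu_i}2)L(s)$ satisfies $|\Phi(s)|=|\Phi(1-\bar s)|$.
\end{enumerate}
These are classical for Dedekind zeta functions. For $L(s,\pi)$ see \cite{RuSa}; the second bound in (L1) comes from the simple pole of $L(s,\pi\times\tilde\pi)$. By Jensen's formula, $L$ has $O(\log T)$ zeros with $\beta\ge\frac12$ and $|\gamma-T|\le1$.

Jiang \cite[Theorems 1.1 and 1.2]{Jia} proved Hypothesis H, and in particular that
\begin{equation}\label{H}
\sum_p\sum_{\ell\ge2}\frac{|a_\pi(p^\ell)|^2}{p^{\ell}}<\infty .
\end{equation}
Hypothesis H implies Selberg orthogonality \cite[Theorem 2.2]{MT}. In view of \eqref{H} we may write this as
\begin{equation}\label{orth}
\sum_{n\le y}\frac{b_\pi(n)\overline{b_{\pi'}(n)}}n=\one_{\pi\cong\pi'}\log\log y+O(1)\qquad(y\ge3).
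\end{equation}

Fix $L_1,\dots,L_r$, with coefficients $a_j$ and $b_j$, and put $c_p=\sum_j\sum_{\ell\ge1}|a_j(p^\ell)|p^{-\ell/2}$. The next lemma takes the place of GRC.

\begin{lem}\label{cp}
We have $c_p\ll p^{-\varpi}$ and $\sum_pc_p^3<\infty$. For $y\ge2$,
\[
\sum_{p\le y}c_p^2\ll\log\log(2y),\qquad\sum_{p\le y}c_p^2\Big(\frac{\log p}{\log y}\Big)^{1/8}\ll1 .
\]
\end{lem}

\begin{proof}
The first bound is immediate from (L1). The terms with $\ell>2/\varpi$ contribute $O(p^{-2})$ to $c_p$. Applying Cauchy--Schwarz and (L1) to the other terms gives $\sum_{p\le y}c_p^2\log p\ll\log y$. Hence $\sum_{\sqrt y<p\le y}c_p^2\ll1$. The remaining claims follow on splitting the primes into ranges of this kind.
\end{proof}

\subsection{Notation and the random model}
Fix $0<\theta\le1$ and $K\ge2$. Let $T^\theta\le H\le T$ and $|t_j|\le T/2$, and let $k\in\mathbb R^r$ satisfy $\sum|k_j|\le K-2$. In this section the $k_j$ may be negative. Let $\nu$ be the largest integer power of $2$ with $\nu\le\theta/8$, and write
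\[
\LL=\log T,\qquad x=T^\nu,\qquad g_j(n)=b_j(n)n^{-1/2-it_j},\qquad\langle f\rangle=\frac1H\int_T^{T+H}f(t)\dd t .
\]
Let $V_1$ be the power of $2$ in $[\LL^2,2\LL^2)$, and let $V_0$ be a large constant power of $2$. A \emph{scale} is a power of $2$ in $[V_0,V_1]$. We take $V_0$ large in terms of the fixed data and the parameters $\varepsilon,\delta,\eta$ of Section 3, and then take $T$ large in terms of $V_0$. Implied constants may depend on the $L_j$, $K$ and $\theta$. In lemmas and propositions they do not depend on $V_0$ unless this is indicated.

Let the $X(p)$ be independent and uniform on the unit circle, with law $\PP$ and expectation $\E$. Extend $X$ completely multiplicatively. We regard a function of $X$ also as a function of $t$, by putting $X(n)=n^{-it}$. A \emph{polynomial of length $N$} is a linear combination of the $X(n)\overline{X(n')}$ with $nn'\le N$. Lengths multiply under products. Distinct frequencies $\log(n/n')$ in such a polynomial $P$ are at least $N^{-2}$ apart, so the mean value theorem of Montgomery and Vaughan \cite{MV} gives $\langle|P|^2\rangle=(1+O(N^2/H))\E|P|^2$. Since $x^4\le H^{1/2}$,
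\begin{equation}\label{mv}
\langle|P|^2\rangle=(1+o(1))\,\E|P|^2\qquad\text{if $P$ has length at most $x^2$.}
\end{equation}

Define vectors $U(V),\Delta(V)\in\mathbb R^r$ by
\[
U_j(V)=\re\sum_{n\le T^{1/V}}g_j(n)X(n),\qquad\Delta(V)=U(V)-U(2V),
\]
so that $U(V)=0$ for $V\ge V_1$. Put
\[
Z(V)=\E e^{2k\cdot U(V)},\qquad\PP_V=\frac{e^{2k\cdot U(V)}}{Z(V)}\,\PP,\qquad\M=\exp\Big(\sum_{n\le T}\Big|\sum_jk_jg_j(n)\Big|^2\Big),
\]
and let $\E_V$ be the expectation under $\PP_V$. By \eqref{H}, $\M$ has the order of the right-hand side in Theorem \ref{shifted}. For distinct $\pi_j$ and $t_j=0$, \eqref{orth} gives $\M\asymp\LL^{|k|^2}$, where $|k|$ is the Euclidean norm.

Call $R=\sum_{n\le y}e(n)X(n)$ \emph{tame} if, for some $j$, we have $|e(n)|\le|g_j(n)|(\log n/\log y)^{1/8}$ for all $n\le y$. Call a measure $\mu$ on our probability space \emph{$C$-subgaussian} if
\[
\int e^{\lambda\re R}\dd\mu\le Ce^{C\lambda^2}\qquad\text{for all tame $R$ and all $\lambda\ge0$.}
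\]
Such a measure has mass at most $C$. Applying the definition to $\pm R$ and $\pm iR$, and then taking $\lambda=\sqrt q$, we find
\begin{equation}\label{subg}
\int e^{\lambda|R|}\dd\mu\le4Ce^{2C\lambda^2},\qquad\|R\|_{L^q(\mu)}\ll_C\sqrt q\quad(q\ge1).
\end{equation}

\begin{lem}\label{tilt}
For $V\ge1$ we have $Z(V)\ll\M$ and $Z(V)\gg_V\M$. The measure $\PP_V$ is $O(1)$-subgaussian.
\end{lem}

\begin{proof}
Write $U(V)=\sum_pU_p$, where $U_p$ collects the powers of $p$. The $U_p$ are independent, have mean zero and satisfy $|U_p|\le c_p\ll1$. So $\log\E e^{2k\cdot U_p}=2\E(k\cdot U_p)^2+O(c_p^3)$, and
\[
\log Z(V)=\sum_{n\le T^{1/V}}\Big|\sum_jk_jg_j(n)\Big|^2+O(1).
\]
By (L1), the terms with $T^{1/V}<n\le T$ contribute $O(V)$ to $\log\M$. This proves the first claim.

Decompose a tame $R$ in the same way, so that $\|R_p\|_\infty\le c_p(\log p/\log y)^{1/8}$. Under $\PP_V$ the $X(p)$ are still independent, and $X(p)$ has density $1+O(c_p)$. Hence $\E_VR_p\ll c_p\|R_p\|_\infty$. By Hoeffding's lemma and Lemma \ref{cp},
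\[
\log\E_Ve^{\lambda\re R}\le\lambda\sum_{p\le y}|\E_VR_p|+\frac{\lambda^2}2\sum_{p\le y}\|R_p\|_\infty^2\ll1+\lambda^2.\qedhere
\]
\end{proof}

\subsection{Good sets and their weighted measures}
Let $S_j(z)=\sum_{n\le x}g_j(n)X(n)n^{-z/\LL}$. For a scale $V$, and a power of two $W$ with $1/\nu\le W\le V$, put
\[
P_{j,V,W}(z)=\begin{cases}\displaystyle\sum_{T^{1/(2W)}<n\le T^{1/W}}g_j(n)X(n)n^{-z/\LL}&(W<V),\\[4mm]\displaystyle\sum_{n\le T^{1/V}}g_j(n)X(n)(n^{-z/\LL}-1)&(W=V).\end{cases}
\]
Then $\re S_j(z)-U_j(V)=\re\sum_WP_{j,V,W}(z)$. We identify $\mathbb C$ with $\mathbb R^2$, let $\mathcal R_V=[V/8,11V]\times[-4V^2,4V^2]$, and define
\[
D_V=\sum_j\Big(\Big|\frac{\Delta_j(V)}{V^{3/4}}\Big|^{2\nu V}+\sum_W\iint_{\mathcal R_V}\Big|\frac{P_{j,V,W}(z)}{V^{3/4}}\Big|^{2\nu W}\dd^2z\Big).
\]
The numbers $\nu V$ and $\nu W$ are positive integers. So $D_V$ is made up, by summation and integration, of terms $|P|^2$ with $P$ of length at most $x$. By the sub-mean value inequality on discs of radius $1$, the condition $D_V\le1$ implies
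\begin{equation}\label{reg}
|\Delta_j(V)|\le V^{3/4},\qquad|\re S_j(z)-U_j(V)|\le V^{4/5}\quad\text{on }[V/4,10V]\times[-3V^2,3V^2].
\end{equation}

In what follows $V$ is a scale or $2V_1$, and $W$ runs over scales. Define
\[
\G_V=\{t\in[T,T+H]:D_W\le1\text{ for all }W\ge V\}.
\]
In particular $\G_{2V_1}=[T,T+H]$. With $E_N(w)=\sum_{n\le N}w^n/n!$ and $\tau\in\mathbb C^r$, set
\[
\N_V(\tau)=\prod_{W\ge V}E_{\lfloor W^{7/8}\rfloor}(\tau\cdot\Delta(W)),\qquad\Xi_V=\prod_{W\ge V}\big(1+e^{4K|\Delta(W)|-W^{7/8}}\big)-1 .
\]
The polynomial $\N_V(\tau)$ has length at most $T^{\sum W^{-1/8}}\le x$. From
\[
|e^{-w}E_N(w)-1|=\Big|\int_0^we^{-u}\frac{u^N}{N!}\dd u\Big|\le e^{|w|}\frac{|w|^{N+1}}{(N+1)!}\le e^{4|w|-N-1}
\]
we obtain
\begin{equation}\label{trunc}
|e^{-\tau\cdot U(V)}\N_V(\tau)-1|\le\Xi_V\qquad(|\tau|\le K).
\end{equation}
By \eqref{reg}, we have $\Xi_V\le1/V_0$ on $\G_V$.

\begin{lem}\label{norms}
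Let $\mu$ be $C$-subgaussian, and let $V_0$ be large in terms of $C$. Then
\[
\|\Xi_V\|_{L^4(\mu)}\le1/V_0,\qquad\|D_V\|_{L^2(\mu)}\le e^{-\nu V/10}
\]
for all scales $V$.
\end{lem}

\begin{proof}
Expand $\Xi_V$ as a sum over nonempty sets $\mathcal S$ of scales. Each $\Delta_j(W)$ is twice the real part of a tame sum. If $\#\mathcal S=n$, then H\"older's inequality with $nr$ factors and \eqref{subg} give
\[
\Big\|\prod_{W\in\mathcal S}e^{4K|\Delta(W)|}\Big\|_{L^4(\mu)}\le e^{O_C(n^2)}\le\prod_{W\in\mathcal S}e^{W^{7/8}/2},
\]
because $\max\mathcal S\ge2^{n-1}V_0$. Therefore $\|\Xi_V\|_{L^4(\mu)}\le\prod_W(1+e^{-W^{7/8}/2})-1\le1/V_0$.

Now let $z\in\mathcal R_V$, and let $W$ be as in the definition of $D_V$. If $n>T^{1/(2W)}$, then $|n^{-z/\LL}|\le e^{-V/(16W)}$. If $n\le y=T^{1/V}$, then
\[
|n^{-z/\LL}-1|\le\min\Big(2,\,5V\frac{\log n}{\log y}\Big)\le3V^{1/8}\Big(\frac{\log n}{\log y}\Big)^{1/8}.
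\]
In either case $P_{j,V,W}(z)$ is $4V^{1/8}e^{-V/(16W)}$ times a tame sum. By \eqref{subg} with $q=4\nu W\le V$,
\[
\big\||V^{-3/4}P_{j,V,W}(z)|^{2\nu W}\big\|_{L^2(\mu)}\le\big(O_C(V^{-1/8})\,e^{-V/(16W)}\big)^{2\nu W}\le e^{-\nu V/8}.
\]
The same bound holds for the term involving $\Delta_j(V)$. Minkowski's inequality gives $\|D_V\|_{L^2(\mu)}\ll V^4e^{-\nu V/8}$, which suffices.
\end{proof}

\begin{prop}\label{means}
We have
\begin{enumerate}
\item[(a)] $\langle\one_{\G_V}e^{2k\cdot U(V)}\rangle\ll\M$ if $V$ is a scale or $2V_1$;
\item[(b)] $\langle\one_{\G_{2V}\setminus\G_V}e^{2k\cdot U(2V)}\rangle\ll\M e^{-\nu V/10}$ if $V$ is a scale;
\item[(c)] $\langle\one_{\G_{V_0}}e^{2k\cdot U(V_0)}\rangle\gg Z(V_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{trunc} and Lemmas \ref{tilt} and \ref{norms}, we have $\E\N_V(k)^2=(1+O(1/V_0))Z(V)$. Likewise, for any scale $W$,
\[
\E\big[\N_V(k)^2D_W\big]\le Z(V)\|1+\Xi_V\|^2_{L^4(\PP_V)}\|D_W\|_{L^2(\PP_V)}\ll Z(V)e^{-\nu W/10}.
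\]
By \eqref{mv}, both estimates hold with $\langle\cdot\rangle$ in place of $\E$. On $\G_V$ we have $\N_V(k)^2\asymp e^{2k\cdot U(V)}$. The three claims now follow from $\one_{\G_V}\le1$, from $\one_{\G_{2V}\setminus\G_V}\le D_V$, and from $\one_{\G_{V_0}}\ge1-\sum_WD_W$, respectively.
\end{proof}

\section{An induction on scales}
Let $m$ be the largest of the degrees of the $L_j$. We begin with a scale-free form of Backlund's argument.

\begin{lem}\label{compact}
For every $\varepsilon>0$ there is a $\delta\in(0,1)$ with the following property. Let $h$ be subharmonic on $\mathcal B=(-20,20)\times(-1,1)$, and suppose that
\begin{enumerate}
\item[(i)] $h(w)\le1$ and $h(-\bar w)\le h(w)+2m\re w$ whenever $\re w\ge0$;
\item[(ii)] $|h|\le\delta$ on $(2,3)\times(-1,1)$;
\item[(iii)] the Riesz measure of $h$ has mass at most $\delta$ in $\re w>\delta$.
\end{enumerate}
Then $h\le\varepsilon$ on the real segment $[0,10]$.
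\end{lem}

\begin{proof}
Suppose that $h_n$ is a counterexample with $\delta=1/n$. These functions are uniformly bounded above by (i), and do not tend to $-\infty$ by (ii). By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor}, a subsequence converges in $L^1_{\mathrm{loc}}(\mathcal B)$ to a subharmonic function $h$, and along it $\limsup_n\sup_Jh_n\le\sup_Jh$ for every compact $J\subset\mathcal B$.

By (iii), $h$ is harmonic in $\re w>0$. By (ii), it vanishes there identically. Then (i) gives $h(w)\le2m|\re w|$ almost everywhere, and hence everywhere by the sub-mean value inequality. Thus $h\le0$ on $J=[0,10]$, which is a contradiction.
\end{proof}

Let $\omega_0>0$ be the minimum, over points of the real segment $[\frac12,1]$, of the harmonic measure of the right side of the rectangle $[\frac14,10]\times[-1,1]$. Fix $0<\varepsilon\le\omega_0\nu$. Let $\delta$ be given by Lemma \ref{compact}, and let $\eta=c\delta^3$ for a small absolute constant $c>0$.

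Given $t\in[T,T+H]$ and an index $j$, write
\[
F(z)=L_j\big(\tfrac12+i(t+t_j)+z/\LL\big),\qquad f(z)=F(z)e^{-S_j(z)},
\]
and let $\Omega_V=\{z:\re z\ge V,\ |\im z|\le(\re z)^2\}$. A pole of $F$ has $\re z=\LL/2$ and $|\im z|\gg T$, so it lies outside all the regions used below. The two statements in our induction are
\begin{align*}
(\mathrm I_V)\qquad&|f(z)-1|\le\tfrac12\quad\text{on }\Omega_V,\\
(\mathrm{II}_V)\qquad&\log|F(z)|\le U_j(V)+\varepsilon V\quad\text{on }[0,10V]\times[-2V^2,2V^2].
\end{align*}
For $\re z\ge2\LL$ we have $\log f(z)=\sum_{n>x}g_j(n)n^{-it-z/\LL}$ with $|g_j(n)|\le m$. Hence
\begin{equation}\label{far}
f(z)-1\ll xe^{-\nu\re z}\qquad(\re z\ge2\LL).
\end{equation}

For a scale $V$, let $\mathcal C_V$ be the set of $t\in[T,T+H]$ such that some $L_j$ has an $\eta$-crowded zero with $(\beta-\frac12)\LL\ge\delta V$ and $|\gamma-t-t_j|\le3V^2/\LL$. Such a zero has $d(\rho)\ge\delta V/2$. So under Hypothesis B, all the $\mathcal C_V$ are empty once $V_0$ is large. This is our only use of that hypothesis.

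\begin{lem}\label{stepA}
Let $V$ be a scale. Suppose that $(\mathrm I_V)$ and $(\mathrm{II}_{2V})$ hold, that $D_V\le1$, and that $t\notin\mathcal C_V$. Then $(\mathrm{II}_V)$ holds.
\end{lem}

\begin{proof}
For real $|y|\le2V^2$ we apply Lemma \ref{compact} to
\[
h(w)=V^{-1}\big(\log|F(iy+Vw)|-U_j(V)\big).
\]
The points $z=iy+Vw$ with $w\in\mathcal B$ have $|\im z|\le3V^2$.

For $\re w\ge0$, statement $(\mathrm{II}_{2V})$ and \eqref{reg} give $h(w)\le2\varepsilon+V^{-1/4}\le1$. The functional equation and Stirling's formula give
\[
\log|F(-\bar z)|=\log|F(z)|+(m_j+O(1/\LL))\re z,
\]
where $m_j$ is the degree of $L_j$. This verifies (i).

If $2<\re w<3$, then $z\in\Omega_V$. So $(\mathrm I_V)$ and \eqref{reg} give $|h(w)|\le(\log2+V^{4/5})/V\le\delta$, which is (ii).

For (iii) we must show that $F$ has at most $\delta V$ zeros in $(\delta V,20V)\times(y-V,y+V)$. Choose a maximal $\delta V/2$-separated subset of these zeros. It has $O(\delta^{-2})$ elements, and every zero in the rectangle is counted by $n(\rho)$ for one of the corresponding zeros $\rho$ of $L_j$. None of these $\rho$ is $\eta$-crowded, so $n(\rho)<\eta\,d(\rho)\le21\eta V$. The total is $O(\eta\delta^{-2}V)$, which is at most $\delta V$ by the choice of $\eta$.
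\end{proof}

\begin{lem}\label{stepB}
Let $V$ be a scale. Suppose that $(\mathrm I_V)$ holds, that $D_V\le1$, and that the inequality in $(\mathrm{II}_V)$ holds on $[V/4,10V]\times[-2V^2,2V^2]$. Then $(\mathrm I_{V/2})$ holds.
\end{lem}

\begin{proof}
We first show that $(\mathrm I_V)$ improves itself further to the right. The function
\[
G(z)=(f(z)-1)\,e^{\nu(z-2\sqrt z)}
\]
is holomorphic on $\Omega_V$. It is bounded there by $(\mathrm I_V)$ and \eqref{far}, with a bound depending on $T$. On the boundary of $\Omega_V$, either $\re z=V$ or $\re z=|\im z|^{1/2}\le2\re\sqrt z$. So $|G|\le e^{\nu V}$ on the boundary, and by the Phragm\'en--Lindel\"of principle throughout $\Omega_V$. If $\re z=10V$ and $|\im z|\le2V^2$, then $|\sqrt z|\le2V$, and we obtain
\[
|f(z)-1|\le e^{-5\nu V}.
\]
On all of $[V/4,10V]\times[-2V^2,2V^2]$, our assumption and \eqref{reg} give
\[
|f(z)-1|\le1+e^{\varepsilon V+V^{4/5}}\le e^{2\varepsilon V}.
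\]

Now let $z_0\in\Omega_{V/2}\setminus\Omega_V$, so that $V/2\le\re z_0<V$ and $|\im z_0|\le V^2$. Apply the two constants theorem to $f-1$ on $[V/4,10V]\times[\im z_0-V,\im z_0+V]$. This yields
\[
\log|f(z_0)-1|\le2\varepsilon V-5\omega_0\nu V\le-3\omega_0\nu V\le-1.\qedhere
\]
\end{proof}

\begin{prop}\label{pointwise}
Let $V$ be a scale or $2V_1$. Suppose that $t\in\G_V$ and that $t\notin\mathcal C_W$ for all scales $W\ge V$. Then $(\mathrm{II}_V)$ and $(\mathrm I_{V/2})$ hold for every $j$. In particular,
\[
\log|L_j(\tfrac12+i(t+t_j))|\le U_j(V)+\varepsilon V.
\]
\end{prop}

\begin{proof}
Statement $(\mathrm I_{V_1})$ follows from \eqref{far}. Statement $(\mathrm{II}_{2V_1})$ holds because $U_j(2V_1)=0$ and $V_1\ge\LL^2$, while $\log|F|\le O(\LL)$ in the region concerned by (L2). This is the case $V=2V_1$. Lemmas \ref{stepA} and \ref{stepB} take us from $2V$ to $V$.
\end{proof}

\section{Lower bound for moments}
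From now on $k_j\ge0$, unless we say otherwise, and we take $\varepsilon=\nu\min(\omega_0,1/(80K))$. Then
\begin{equation}\label{eps}
4\varepsilon(k_1+\dots+k_r)\le\nu/20 .
\end{equation}
Let $Y(t)$ be the vector with entries $Y_j(t)=\log|L_j(\frac12+i(t+t_j))|$. When a scalar is added to a vector, it is added to each entry.

\begin{lem}\label{transfer}
Assume Hypothesis B. There is a constant $C_0$, depending on $V_0$, such that
\[
\langle\Psi(Y)\rangle\ge\tfrac14\big\langle\one_{\G_{V_0}}\Psi(U(V_0)-C_0)\big\rangle
\]
for every Borel function $\Psi\ge0$ that is nondecreasing in each variable.
\end{lem}

\begin{proof}
Let $t\in\G_{V_0}$. By Proposition \ref{pointwise}, the superharmonic function $u(z)=U_j(V_0)+V_0-\log|F(z)|$ is nonnegative on the square $[0,2V_0]\times[-V_0,V_0]$. At the centre, $(\mathrm I_{V_0})$ and \eqref{reg} give $u(V_0)\le2V_0$. Harmonic measure at the centre has density $\gg_{V_0}1$ on the segment from $-i$ to $i$. Therefore $\int_{-1}^1u(iy)\dd y\ll_{V_0}1$.

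It follows that, for $C_0$ large and for all $y\in[-1,1]$ outside a set of measure $\frac12$, we have $Y_j(t+y/\LL)\ge U_j(V_0)-C_0$ for every $j$. Here $U(V_0)$ is evaluated at $t$. The $y\in[-1,1]$ with $t+y/\LL\in[T,T+H]$ form a set of measure at least $1$. So the integral of $\Psi(Y(t+y/\LL))$ over this set is at least $\frac12\Psi(U(V_0)-C_0)$. Integrate over $t\in\G_{V_0}$ and apply Fubini's theorem.
\end{proof}

Take $\Psi(y)=e^{2k\cdot y}$. Proposition \ref{means}(c) and Lemma \ref{tilt} give $\langle e^{2k\cdot Y}\rangle\gg\M$. This is the lower bound in Theorem \ref{shifted}, and hence in Theorem \ref{main}.

\section{Upper bound for moments}

\subsection{Proof of Theorems \ref{main}, \ref{uncond}(i) and \ref{shifted}}
Given $t$, let $V$ be the largest scale for which $D_V>1$ or $t\in\mathcal C_V$. Then Proposition \ref{pointwise} applies at $2V$. If there is no such scale, it applies at $V_0$. In view of \eqref{eps}, we have unconditionally
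\[
e^{2k\cdot Y}\le e^{\nu V_0}\one_{\G_{V_0}}e^{2k\cdot U(V_0)}+\sum_Ve^{\nu V/20}\big(\one_{\G_{2V}\setminus\G_V}+\one_{\G_{2V}\cap\mathcal C_V}\big)e^{2k\cdot U(2V)}.
\]
By Proposition \ref{means}(a) and (b),
\begin{equation}\label{upper}
\langle e^{2k\cdot Y}\rangle\ll_{V_0}\M+\sum_Ve^{\nu V/20}\big\langle\one_{\G_{2V}\cap\mathcal C_V}e^{2k\cdot U(2V)}\big\rangle .
\end{equation}
Under Hypothesis B the last sum vanishes. This completes the proof of Theorem \ref{shifted}. Theorem \ref{main} follows from \eqref{orth} on summing over dyadic intervals.

For Theorem \ref{uncond}(i), take $\theta=1$, $t_j=0$ and $K=2+2\sum k_j$. This fixes $\varepsilon$, $\delta$ and $\eta$. Choose $V_0\ge2d_0/\delta$. By Cauchy--Schwarz, and Proposition \ref{means}(a) with $2k$ in place of $k$,
\[
\big\langle\one_{\G_{2V}\cap\mathcal C_V}e^{2k\cdot U(2V)}\big\rangle\ll\LL^{2|k|^2}\langle\one_{\mathcal C_V}\rangle^{1/2}\le e^{-V}+e^V\LL^{4|k|^2}\langle\one_{\mathcal C_V}\rangle .
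\]
Each crowded zero contributes $O(V^2)$ to the measure of $\mathcal C_V$. It contributes only if $\gamma\le3T$ and $d(\rho)\ge\delta V/2\ge d_0$. Since $\sum_{V\le2d/\delta}V^2e^{2V}\ll e^{6d/\delta}$, we deduce from \eqref{upper} that
\[
\int_T^{2T}e^{2k\cdot Y}\dd t\ll T\LL^{|k|^2}+\LL^{4|k|^2}\sum_j\Sigma_{\pi_j}(3T;\eta,6/\delta,d_0).
\]
Summing over dyadic intervals proves the claim, with $A=\max(6/\delta,4|k|^2+1)$.\qed

\subsection{Proof of Theorem \ref{uncond}(ii)}
Here $\eta$ and $A$ are given, and from Section 3 we use only \eqref{far} and Lemma \ref{stepB}. Take $r=1$, $t_1=0$ and $\theta=1$, so that $\nu=\frac18$. For this proof only, set
\[
M=480A+2,\qquad\varepsilon=\min\big(\omega_0\nu,\ \eta/(9M^2)\big),\qquad K=2+1/\varepsilon,\qquad q=\lceil1/\varepsilon\rceil .
\]
For a scale $V$, let $\mathcal E_V$ be the set of $t\in[T,2T]$ for which at least one of the following holds:
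\begin{enumerate}
\item $t\notin\G_V$;
\item $t\in\G_V$, and $U(W)<-\varepsilon W/2$ for some scale $W\ge V$;
\item $\log|F(z)|>\varepsilon V/2$ for some $z$ with $\re z\ge1$ and $|\im z|\le\LL^5$.
\end{enumerate}

The first set has measure $\ll Te^{-V/80}$, by Proposition \ref{means}(b) with $k=0$. The second has measure $\ll T\LL^{O(1)}e^{-V}$, by Proposition \ref{means}(a) with $k=-1/\varepsilon$. For the third we use the bound
\[
|L(s)|^{2q}\ll1+\LL\int_{|y-\im s|\le\LL}|L(\tfrac12+iy)|^{2q}\dd y\qquad(\re s\ge\tfrac12+1/\LL,\ \im s\asymp T).
\]
This is trivial for $\re s\ge2$. Otherwise it follows on integrating $L(w)^{2q}e^{(w-s)^2}/(w-s)$ around $[\frac12,3]\times[\im s-\LL,\im s+\LL]$. So (3) implies $e^V\ll\LL\int_{|y-t|\le2\LL^4}|L(\frac12+iy)|^{2q}\dd y$. Altogether,
\begin{equation}\label{EV}
\meas\mathcal E_V\ll e^{-V/80}\LL^{O(1)}\Big(T+\int_1^{3T}|L(\tfrac12+it)|^{2q}\dd t\Big).
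\end{equation}

Let $t\in[T,2T]\setminus\mathcal E_V$. For every scale $W\ge V$ we have $\log|F|\le\varepsilon V/2\le U(W)+\varepsilon W$ on the rectangle required in Lemma \ref{stepB}. Descending from $(\mathrm I_{V_1})$, we obtain $(\mathrm I_V)$. With \eqref{reg} this gives $\log|F(V)|\ge-\varepsilon V$. By Jensen's formula on the disc $|z-V|\le V-1$, the zeros $z$ of $F$ in that disc satisfy
\[
\sum_z\log\frac{V-1}{|z-V|}\le2\varepsilon V .
\]
Suppose that $\rho$ is a zero of $L$ with
\begin{equation}\label{range}
T\le\gamma\le2T,\qquad V/M\le(\beta-\tfrac12)\LL<2V/M,
\end{equation}
and that $|\gamma-t|\le1/\LL$. Each zero counted by $n(\rho)$ corresponds to a $z$ with $|z-V|\le V+1-V/(2M)$. It therefore contributes at least $1/(4M)$ to the sum above. Hence $n(\rho)\le8M\varepsilon V\le8M^2\varepsilon\,d(\rho)<\eta\,d(\rho)$.

Consequently, if a zero satisfying \eqref{range} is $\eta$-crowded, then every $t\in[T,2T]$ within $1/\LL$ of $\gamma$ lies in $\mathcal E_V$. The number of such zeros is thus $\ll\LL^2\meas\mathcal E_V$, and each has weight $e^{Ad(\rho)}\le e^{3AV/M}\le e^{V/160}$. The zeros with $\beta>\frac12$ and $T\le\gamma\le2T$ that satisfy \eqref{range} for no scale have bounded weight, and there are $O(T\LL)$ of them. It remains to insert \eqref{EV}, and to sum over $V$ and over dyadic intervals.\qed

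\section{Proof of Theorem \ref{tails}}
We return to the choice of $\varepsilon$ in Section 4. Take $L_j=L(s,\pi_j)$, $t_j=0$ and $\theta=1$, and put $\sigma^2=\frac12\log\LL$. We need a version of Proposition \ref{means} in which $U(V)$ is confined to a ball of bounded radius.

Fix a smooth even function $\phi\ge0$ on $\mathbb R^r$, supported in the unit ball and with integral $1$. Let
\[
\psi(y)=\int\phi(\xi)e^{i\xi\cdot y}\dd\xi,\qquad\kappa(y)=(1+|y|)^{-r}.
\]
Then $\psi$ is real, $\psi\ll\kappa$, and $\psi(y)\ge\frac12$ for $|y|\le1$. Also
\begin{equation}\label{psi2}
\psi(y)^2=\int_{|\xi|\le2}(\phi*\phi)(\xi)e^{i\xi\cdot y}\dd\xi .
\end{equation}

\begin{lem}\label{local}
Let $1\le V\le2\log\LL$ and $u\in\mathbb R^r$. The measure $\mu=\sigma^r\kappa(U(V)-u)^2\,\PP_V$ is $O(1)$-subgaussian. If $|u-2\sigma^2k|\le3r\sigma$, then $\E_V\psi(U(V)-u)^2\gg\sigma^{-r}$.
\end{lem}

\begin{proof}
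Write $U=U(V)=\sum_pU_p$ as before, and let $\Gamma_p$ be the covariance matrix of $U_p$ under $\PP$. By \eqref{orth}, $\sum_p\Gamma_p=\sigma^2\mathrm{Id}+O(\log\sigma)$. By Lemma \ref{cp}, the same is true of the sum over $p>\LL$.

Let $R$ be tame and $0\le\lambda\le\sigma$. Let $\PP'$ be the probability measure proportional to $e^{\lambda\re R}\,\PP_V$. Under $\PP'$ the $X(p)$ are independent. For $p>\LL$ they have density at least $\frac12$, since $\sigma c_p=o(1)$. If $U_p^*$ is an independent copy of $U_p$, then for such $p$ and $|\xi|\le2$,
\[
|\E'e^{i\xi\cdot U_p}|^2=\E'\cos\big(\xi\cdot(U_p-U_p^*)\big)\le1-\tfrac14\E'\big(\xi\cdot(U_p-U_p^*)\big)^2\le1-\tfrac18\,\xi\cdot\Gamma_p\xi .
\]
Hence
\begin{equation}\label{char}
|\E'e^{i\xi\cdot U}|\le e^{-\sigma^2|\xi|^2/20}\qquad(|\xi|\le2).
\end{equation}
By \eqref{psi2}, $\PP'(|U-u'|\le1)\ll\sigma^{-r}$ for every $u'$. Covering $\mathbb R^r$ by unit balls gives $\E'\kappa(U-u)^2\ll\sigma^{-r}$. In other words $\int e^{\lambda\re R}\dd\mu\ll\E_Ve^{\lambda\re R}$, and Lemma \ref{tilt} applies. For $\lambda>\sigma$ we use Lemma \ref{tilt} together with $\sigma^r\kappa^2\ll e^{\lambda^2}$. This proves the first claim.

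Under $\PP_V$, the vector $U_p$ has mean $2\Gamma_pk+O(c_p^3)$, covariance $\Gamma_p+O(c_p^3)$ and third moments $O(c_p^3)$. So $\E_Ve^{i\xi\cdot(U-2\sigma^2k)/\sigma}=e^{-|\xi|^2/2}+o(1)$, locally uniformly in $\xi$. We insert this in \eqref{psi2}, and use \eqref{char} with $\lambda=0$ for dominated convergence. The result is
\[
\sigma^r\E_V\psi(U-u)^2=(2\pi)^{r/2}(\phi*\phi)(0)\exp\Big(-\frac{|u-2\sigma^2k|^2}{2\sigma^2}\Big)+o(1),
\]
uniformly in $u$. The second claim follows.
\end{proof}

\begin{prop}\label{localmeans}
Write $\chi_V(u,a)=\one_{|U(V)-u|\le a}\,e^{2k\cdot U(V)}$. There is a constant $C_1$ such that, for all $u\in\mathbb R^r$ and all scales $V$,
\begin{enumerate}
\item[(a)] $\langle\one_{\G_{V_0}}\chi_{V_0}(u,1)\rangle\ll Z(V_0)\sigma^{-r}$;
\item[(b)] $\langle\one_{\G_{2V}\setminus\G_V}\chi_{2V}(u,1)\rangle\ll\M\sigma^{-r}e^{-\nu V/15}$;
\item[(c)] $\langle\one_{\G_{V_0}}\chi_{V_0}(u,C_1)\rangle\gg Z(V_0)\sigma^{-r}$, provided that $|u-2\sigma^2k|\le3r\sigma$.
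\end{enumerate}
\end{prop}

\begin{proof}
For $V>\log\LL$, part (b) follows from Proposition \ref{means}(b). For a scale $V\le2\log\LL$, consider
\[
\mathcal Q_V=\int\phi(\xi)e^{-i\xi\cdot u}\N_V(k+i\xi)\dd\xi ,
\]
which is a polynomial of length at most $x$. By \eqref{trunc} and Cauchy's estimates, the derivatives of order at most $r$ of $e^{-\tau\cdot U(V)}\N_V(\tau)-1$ are $O(\Xi_V)$ at $\tau=k+i\xi$ with $|\xi|\le1$. Integration by parts therefore gives
\begin{equation}\label{Q}
\mathcal Q_V=e^{k\cdot U(V)}\Big(\psi(U(V)-u)+O\big(\Xi_V\,\kappa(U(V)-u)\big)\Big).
\end{equation}
In particular, on $\G_V$,
\begin{equation}\label{Qgood}
\chi_V(u,1)\ll|\mathcal Q_V|^2\ll e^{2k\cdot U(V)}\kappa(U(V)-u)^2 .
\end{equation}
We now apply Lemma \ref{norms} to the measure $\mu$ of Lemma \ref{local}. Together with \eqref{mv} and \eqref{Q}, it shows that for all scales $W$,
\[
\langle|\mathcal Q_V|^2\rangle\ll Z(V)\sigma^{-r},\qquad\langle|\mathcal Q_V|^2D_W\rangle\ll Z(V)\sigma^{-r}e^{-\nu W/10}.
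\]
Parts (a) and (b) follow as in Proposition \ref{means}.

For $u$ as in (c), Lemmas \ref{norms} and \ref{local} and \eqref{Q} give
\[
\big(\E|\mathcal Q_{V_0}|^2/Z(V_0)\big)^{1/2}\ge\big(\E_{V_0}\psi(U(V_0)-u)^2\big)^{1/2}-O(\sigma^{-r/2}/V_0)\gg\sigma^{-r/2}.
\]
Using \eqref{mv} and $\one_{\G_{V_0}}\ge1-\sum_WD_W$, we get $\langle\one_{\G_{V_0}}|\mathcal Q_{V_0}|^2\rangle\gg Z(V_0)\sigma^{-r}$. By \eqref{Qgood} and (a), the $t$ with $|U(V_0)-u|>C_1$ contribute $O(Z(V_0)\sigma^{-r}C_1^{-r})$ to this mean. Taking $C_1$ large and using \eqref{Qgood} once more, we obtain (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tails}]
We may assume that every $v_j\ge1$. Indeed, if $v_j<1$, we can replace $v_j$ by $1$ for the lower bound, and omit $\pi_j$ for the upper bound. Take $k=v/(2\sigma)$, which is bounded in terms of $C$. Then
\[
2\sigma^2k=\sigma v,\qquad2k\cdot\sigma v=|v|^2,\qquad\M\asymp e^{|v|^2/2},\qquad\sigma k_j=v_j/2 .
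\]
We must show that the proportion of $t$ with $Y_j\ge\sigma v_j$ for all $j$ has the order of $\mathcal T=e^{-|v|^2/2}/(v_1\cdots v_r)$.

If such a $t$ lies in $\G_{2V}\setminus\G_V$, then $U_j(2V)\ge\sigma v_j-2\varepsilon V$ for all $j$, by Proposition \ref{pointwise}. So $U(2V)$ is within distance $1$ of a point $u\in\sigma v-2\varepsilon V+r^{-1}\mathbb Z_{\ge0}^r$. By Proposition \ref{localmeans}(b) and \eqref{eps}, the proportion of these $t$ is
\[
\ll\M\sigma^{-r}e^{-\nu V/15}\sum_ue^{-2k\cdot u}\ll\M\sigma^{-r}e^{-\nu V/15}\,\frac{e^{-|v|^2+\nu V/20}}{k_1\cdots k_r}\ll\mathcal Te^{-\nu V/60}.
\]
In the same way, part (a) shows that $\G_{V_0}$ contributes $O_{V_0}(\mathcal T)$. Summing over $V$ gives the upper bound.

For the lower bound, Lemma \ref{transfer} reduces us to the $t\in\G_{V_0}$ with $U_j(V_0)\ge\sigma v_j+C_0$ for all $j$. Consider the balls of radius $C_1$ centred at the points $u$ with
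\[
u_j=\sigma v_j+C_0+C_1+3C_1n_j,\qquad n_j\in\mathbb Z,\quad0\le n_j\le\frac1{3C_1k_j}.
\]
They are disjoint, they lie in the required region, and there are $\gg1/(k_1\cdots k_r)$ of them. Since $1/k_j\le2\sigma$, their centres satisfy the condition in Proposition \ref{localmeans}(c). If $U(V_0)$ lies in one of them, then $e^{2k\cdot U(V_0)}\ll_{V_0}e^{|v|^2}$. So each ball accounts for a proportion $\gg_{V_0}\M\sigma^{-r}e^{-|v|^2}$ of the interval, and together they account for a proportion $\gg\mathcal T$.
\end{proof}

\end{document}
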